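\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}
\def\cK{\mathcal{K}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cI{\mathcal{I}}
\def\sT{\mathsf{T}}
\def\He{\mathrm{He}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Exact storage capacity of Hopfield networks with symmetric weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how many random binary patterns can be fixed points of a Hopfield network with $n$ neurons when the weights are chosen optimally. The classical answer $2n$ of Cover and Gardner ignores the requirement that the weights be symmetric. With symmetry, the best bounds known to us on the number of patterns per neuron are $1$ and $2$. We prove that there is a sharp threshold at $\alpha_s=1/(2\Phi(-x_s))\approx1.632$, where $x_s$ solves $\phi(x)=x\Phi(x)$ and $\phi,\Phi$ are the standard normal density and distribution function. We also determine the optimal stability margin at every load. The proof follows an idea that Stojnic used for $\ell_1$-optimization: a one-sided probabilistic tool is applied to a convex problem and to its dual, and the two bounds meet.
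\end{abstract}

\noindent{\bf Index Terms: Hopfield networks; storage capacity; random linear inequalities; duality.}

\section{Introduction}

This paper is about the following system of linear inequalities. Let $X$ be an $n\times m$ matrix with entries $\pm1$, whose columns are called patterns. Call an $n\times n$ matrix $J$ \emph{admissible} if it is symmetric and has zero diagonal. An admissible $J$ \emph{stores} $X$ if
\begin{equation}
X_{i\mu}(JX)_{i\mu}>0,\qquad 1\le i\le n,\quad 1\le\mu\le m.\label{eq:store}
\end{equation}
Every pattern is then a fixed point of Hopfield's dynamics \cite{Hop}. Equivalently, it is a strict local maximum of $\sigma^TJ\sigma$ on $\{\pm1\}^n$. Writing $J_i$ for the $i$-th row of $J$, the optimal \emph{margin} is
\[
\kappa(X)=\max\Big\{0,\ \sup_J\min_{i,\mu}\frac{X_{i\mu}(JX)_{i\mu}}{\|J_i\|_2}\Big\},
\]
where $J$ ranges over admissible matrices with nonzero rows.

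The entries of $X$ will be independent uniform signs, and we work in the linear regime $m=\lfloor\alpha n\rfloor$ with $\alpha>0$ fixed. ``With high probability'' means with probability tending to one as $n\to\infty$. The \emph{capacity} is the supremum of the $\alpha$ for which $X$ can be stored with high probability.

Earlier results are of two kinds. Those of the first kind fix a rule for $J$. Hebb's rule stores on the order of $n/\log n$ patterns exactly \cite{MPRV}. The projection rule \cite{PGD,KS} works for every $\alpha<1$, so the capacity is at least $1$.

Results of the second kind optimize over $J$. If symmetry is dropped, (\ref{eq:store}) splits into $n$ perceptron problems. Cover's count \cite{Cover} then shows that the capacity is at most $2$. Gardner \cite{Gar} computed the optimal margin of a perceptron, and her formula was proved in \cite{ST} and again in \cite{StoGar}. Symmetry is what gives the network an energy function, but it couples all the rows. Gardner, Gutfreund and Yekutieli \cite{GGY} took up the coupled problem in 1989. Their replica calculation applies to strongly diluted networks, and they treated the fully connected network by simulation. Later experiments \cite{HSK} also store more than one pattern per neuron. We know of no proof that improves either of the bounds $1$ and $2$. Here we show that the capacity is $\alpha_s\approx1.632$ (Theorem \ref{thm:cap}), and we find the limit of $\kappa(X)$ for every $\alpha$ (Theorem \ref{thm:margin}).

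Our plan comes from Stojnic \cite{StoUp}. Gordon's comparison inequality \cite{Gordon} had given lower bounds on the weak thresholds of $\ell_1$-optimization \cite{Sto09}. Stojnic observed that after passing to the Lagrange dual the same inequality gives upper bounds, and that both applications lead to one scalar problem. We use duality in the same way, but we need another one-sided tool. The constraint matrix of (\ref{eq:store}) has order $n^2$ rows and columns and is built from only $nm$ random bits, so Gordon's inequality does not apply. Our tool constructs a matrix with the signs of $X$ in or near a prescribed subspace. Applied to the primal problem it produces weights. Applied to the dual it proves that there are none.

The construction uses several known ingredients. Our diagrams are the graph matrices of \cite{AMP}. Their description by Gaussian variables and Hermite polynomials is in the spirit of \cite{JP,GJKP}. The fixed point in Theorem \ref{thm:fix} is a form of orthogonal approximate message passing \cite{MP}, which was studied for structured matrices in \cite{DSL}. Repairing violated constraints in stages goes back to Kim and Roche \cite{KR}. The work closest in method is that of Potechin and Xu \cite{PX}, who use graph matrices to obtain a sharp bound on the Lov\'asz number of a random graph. For ellipsoid fitting, another structured feasibility problem, the threshold agrees with that of a uniformly random subspace \cite{MW}. That is not so here, since a random subspace of dimension $n^2/2$ would give capacity $1$.

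Section \ref{sec:key} develops the tools. Section \ref{sec:cap} applies them to the capacity and Section \ref{sec:margin} to the margin. Section \ref{sec:disc} lists what remains open.

\section{Key theorems}\label{sec:key}

We use the standard bound $\E\|X\|_{\rm op}^4=O(n^2)$ and three published results. In the first two, $g$ is a polynomial in independent uniform signs, $q\ge2$, and $\partial_e$ is the derivative of its multilinear form in the variable $e$.
\begin{itemize}
\item[(F1)] \cite{Bon} If $g$ has degree $d$, then $\|g\|_q\le(q-1)^{d/2}\|g\|_2$.
\item[(F2)] \cite{BBLM} $\|g-\E g\|_q\le C\sqrt q\,\big\|\big(\sum_e(\partial_eg)^2\big)^{1/2}\big\|_q$ for an absolute constant $C$.
\item[(F3)] \cite{LPRTV,AFMS} For every $\beta>1$ there is $k_0>0$ such that, with high probability, an $n\times m$ matrix $X$ of independent uniform signs with $m\ge\beta n$ satisfies $\|X^Tu\|_1\ge k_0m\|u\|_2$ for all $u\in\R^n$.
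\end{itemize}
Append a row of ones to $X$ and multiply the columns by independent signs. The result is a matrix of independent signs. So for $\alpha>1$, (F3) gives with high probability
\begin{equation}
\|X^Tu+b{\bf 1}\|_1\ge k_0m\|(u,b)\|_2\qquad\text{for all }u\in\R^n,\ b\in\R.\label{eq:kashin}
\end{equation}

\subsection{Dual certificates}

For an $n\times m$ matrix $V$, let $\cJ(V)$ be the off-diagonal part of $(VX^T+XV^T)/n$. It is admissible. By Gordan's alternative, $X$ cannot be stored exactly when some $V\ne0$ has $\cJ(V)=0$ and $X_{i\mu}V_{i\mu}\ge0$ for all $i,\mu$. We need a stable version, which also allows biases $b_i$.

\begin{theorem}[Dual certificates]\label{thm:dual}
Suppose $X_{i\mu}V_{i\mu}\ge c\ge0$ and $\|\cJ(V)_i\|_2\le d$ for all $i,\mu$.
\begin{enumerate}
\item If $\frac1m\sum_\mu X_{i\mu}V_{i\mu}\ge y>0$ for all $i$, then $\kappa(X)\le nd/(2my)$.
\item Suppose that (\ref{eq:kashin}) holds, that $|\sum_\mu V_{i\mu}|\le nd/2$ for all $i$, and that $nd<ck_0m$. Then the only admissible $J$ and $b\in\R^n$ with
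\begin{equation}
X_{i\mu}\big((JX)_{i\mu}+b_i\big)\ge0\quad\text{for all }i,\mu\label{eq:weak}
\end{equation}
are $J=0$, $b=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
For admissible $J$,
\[
\sum_{i,\mu}V_{i\mu}(JX)_{i\mu}=\frac n2\sum_i\ip{\cJ(V)_i,J_i}\le\frac{nd}2\sum_i\|J_i\|_2 .
\]
If $J$ has margin $\kappa>0$, the left side is at least $\kappa my\sum_i\|J_i\|_2$. This proves part 1. Under the assumptions of part 2, (\ref{eq:weak}) gives
\[
ck_0m\sum_i\|(J_i,b_i)\|_2\le\sum_{i,\mu}V_{i\mu}\big((JX)_{i\mu}+b_i\big)\le nd\sum_i\|(J_i,b_i)\|_2,
\]
so all $(J_i,b_i)$ vanish.
\end{proof}

\subsection{Diagrams}

A \emph{diagram} is a finite simple bipartite graph, with row vertices and column vertices, together with an ordered pair of roots. Isomorphisms preserve types and roots, and isomorphic diagrams are identified. Unless stated otherwise, the first root is a row vertex and the second a column vertex. The other vertices are \emph{interior}. A \emph{branch} is a connected component of the interior together with its edges to the roots. An edge joining the roots is the \emph{root edge}.

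Put $N_v=n$ for a row vertex and $N_v=m$ for a column vertex. A diagram $\Gamma$ defines the random matrix
\begin{equation}
\widehat\Gamma_{ij}=\sqrt{nm}\prod_{v}N_v^{-1/2}\ \sum_\varphi\ \prod_{\text{edges }vv'}X_{\varphi(v)\varphi(v')} .\label{eq:hat}
\end{equation}
Here $\varphi$ labels the row vertices injectively by $1,\dots,n$ and the column vertices injectively by $1,\dots,m$, and it gives the roots the labels $i,j$. In each edge the row vertex is written first. We extend $\Gamma\mapsto\widehat\Gamma$ linearly.

Let $p_k$ be the path with $k$ edges, rooted at its ends. Thus $\widehat p_1=X$. We define \emph{series} and \emph{parallel} diagrams recursively.
\begin{enumerate}
\item The paths $p_3,p_5,\dots$ are series.
\item Let $\Gamma_1,\dots,\Gamma_k$ be series, $k\ge2$. Glue them at the roots, and add the root edge if $k$ is even. The result $[\Gamma_1,\dots,\Gamma_k]$ is parallel.
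\item Let $\Gamma$ be parallel. Attach a path of $a$ edges to its row root and a path of $a'$ edges to its column root, and move the roots to the ends of these two \emph{tails}. Call the result $\Gamma^{a,a'}$. Let $\cI=\{(a,a')\in\mathbb Z_{\ge0}^2:a+a'\text{ even}\}$. For $(a,a')\in\cI$ the ends have different types, and we list the row end first. If also $(a,a')\ne(0,0)$, then $\Gamma^{a,a'}$ is series.
\end{enumerate}
By induction, a series diagram has no root edge and exactly one branch, which touches both roots. Hence the branches of $[\Gamma_1,\dots,\Gamma_k]$ are $\Gamma_1,\dots,\Gamma_k$, and its roots have degree at least three. The triple $(\Gamma,a,a')$ is recovered from $\Gamma^{a,a'}$ by repeatedly stripping roots of degree one.

Let $\cH_0$ be the real span of $p_1$ and all series and parallel diagrams. Let $\ip{\Gamma,\Gamma'}$ be the number of isomorphisms from $\Gamma$ to $\Gamma'$, and let $\cH$ be the completion of $\cH_0$ in this inner product. Write $\cS,\cP,\cK$ for the closed spans of the series diagrams, the parallel diagrams and the odd paths. Then
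\[
\cH=\R p_1\oplus\cS\oplus\cP=\cK\oplus\big(\cP\otimes\ell^2(\cI)\big),
\]
where $\Gamma\otimes\delta_{a,a'}=\Gamma^{a,a'}$. We abbreviate $\delta=\delta_{0,0}$. The first decomposition is adapted to entrywise functions, and the second to multiplication by $X$.

\medskip\noindent\emph{Entrywise functions.}
For $Z\in\cS\cap\cH_0$ put $Z^{[0]}=p_1$ and $Z^{[1]}=Z$. For $k\ge2$ let $Z^{[k]}=[Z,\dots,Z]$, expanded multilinearly. Isomorphisms permute branches, so
\[
\ip{Z^{[k]},Z'^{[l]}}=1_{k=l}\,k!\,\ip{Z,Z'}^k .
\]
The definition therefore extends to $\cS$ by continuity. Let $\gamma$ be the standard Gaussian measure and $\He_k$ the monic Hermite polynomials. For $f=\sum_kf_k\He_k/\sqrt{k!}\in L^2(\gamma)$ and a unit vector $Z\in\cS$, set
\[
f[Z]=\sum_{k\ge0}\frac{f_k}{\sqrt{k!}}Z^{[k]}=f_0p_1+f_1Z+f_{\ge2}[Z],\qquad f_{\ge2}[Z]\in\cP .
\]
The map $f\mapsto f[Z]$ is a linear isometry. Since $1-t^k\le k(1-t)$ on $[-1,1]$, unit vectors $Z,Z'$ satisfy
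\begin{equation}
\|f_{\ge2}[Z]-f_{\ge2}[Z']\|^2\le\Big(\sum_{k\ge2}kf_k^2\Big)\|Z-Z'\|^2.\label{eq:lip}
\end{equation}

\medskip\noindent\emph{Multiplication by $X$.}
Let $A$ and $A'$ be the symmetric tridiagonal operators on $\ell^2(\mathbb Z_{\ge0})$ with zero diagonal and off-diagonal entries $\sqrt\alpha,1,\sqrt\alpha,1,\dots$ and $1,\sqrt\alpha,1,\sqrt\alpha,\dots$, respectively. Define $D:\ell^2(\cI)\to\ell^2(\text{even}\times\text{odd})$ as $I\otimes A'$ on pairs of even indices and as $A\otimes I$ on pairs of odd indices. Put $\sT=D^*D$. Then
\begin{equation}
DD^*=A^2\otimes I+I\otimes A'^2,\qquad \sT\delta=\delta+\sqrt\alpha\,(\delta_{0,2}+\delta_{1,1}).\label{eq:DD}
\end{equation}
Define a bounded self-adjoint operator $T$ on $\cH$ by
\begin{equation}
T(W\otimes w)=W\otimes\sT w,\qquad Tp_k=2\big(\sqrt\alpha\,p_{k-2}+(1+\alpha)p_k+\sqrt\alpha\,p_{k+2}\big),\label{eq:T}
\end{equation}
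with $p_{-1}=0$. Finally, put
\[
T_0Y=TY-2\alpha\ip{Y,p_1}p_1,\qquad Q(Y)=2\alpha\ip{Y,T_0Y}.
\]
Both $T$ and $T_0$ preserve $\cH_0$. The next theorem says that these operations describe the random matrices, entry by entry.

\begin{theorem}[Diagram calculus]\label{thm:calc}
Fix $\alpha,C>0$ and a polynomial $f$, and let $n\ge n_0(\alpha,C,f)$. Let $Y\in\cH_0$ and $Z\in\cS\cap\cH_0$ involve only diagrams with at most $s=(\log n)^{1/3}$ vertices, with $\|Y\|\le C$ and $\|Z\|=1$. With probability at least $1-n^{-5}$ the following hold for all $i,\mu$, each equality up to an error of at most $n^{-1/4}$.
\begin{itemize}
\item[(a)] $X_{i\mu}\widehat{f[Z]}_{i\mu}=f(X_{i\mu}\widehat Z_{i\mu})$.
\item[(b)] $\frac1m\sum_\nu X_{i\nu}\widehat Y_{i\nu}=\ip{Y,p_1}$ and $\frac1m\sum_\nu\widehat Y_{i\nu}=0$.
\item[(c)] $(\cJ(\widehat Y)X)_{i\mu}=\widehat{T_0Y}_{i\mu}$ and $\|\cJ(\widehat Y)_i\|_2^2=Q(Y)$.
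\item[(d)] $|\widehat Z_{i\mu}|\le\log n$.
\end{itemize}
\end{theorem}

We prepare the proof with some conventions and two lemmas. All diagrams in it have $O(s)$ vertices. There are $2^{O(s^2)}=n^{o(1)}$ such diagrams, and the coefficients of $Y$ and $Z$ are bounded. Estimates for single diagrams can therefore be summed at the cost of a factor $n^{o(1)}$.

Call a random variable \emph{negligible} if it is a polynomial in $X$ of degree $O(s^2)$ with $L^2$ norm at most $n^{-1/2+o(1)}$. Write $\simeq$ for equality up to a negligible term. By (F1), any fixed $L^q$ norm of a polynomial of this degree is at most $n^{o(1)}$ times its $L^2$ norm. So a negligible variable stays negligible when multiplied by such a polynomial of norm $n^{o(1)}$. Taking $q=40$, it exceeds $n^{-1/4}$ in absolute value with probability at most $n^{-10+o(1)}$. It thus suffices to prove (a)--(c) with $\simeq$.

For a random matrix $M$ put $\|M\|_*^2=\E\|M\|_F^2/(nm)$. If $\Gamma$ has $k$ vertices and no isolated interior vertex, then
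\begin{equation}
\|\widehat\Gamma\|_*^2\le k!\,.\label{eq:norm}
\end{equation}
Indeed, two labelings with the same root labels contribute to the second moment only if they have the same edge image, and then they have the same vertex image. This holds for roots of any types, and also when the roots coincide. All our matrices are equivariant under permutations of the rows and columns of $X$. For those indexed by a row and a column of $X$, $\|M\|_*$ is therefore the $L^2$ norm of every entry.

\begin{lemma}\label{lem:prod}
Let $\Gamma,\Gamma'$ have no isolated interior vertices. Then $\widehat\Gamma_{i\mu}\widehat{\Gamma'}_{i\mu}\simeq\sum_\pi(\widehat{\Delta_\pi})_{i\mu}$. Here $\pi$ ranges over the isomorphisms from a union of branches of $\Gamma$ onto a union of branches of $\Gamma'$, including the empty one. The diagram $\Delta_\pi$ is obtained by gluing $\Gamma$ and $\Gamma'$ at the roots, deleting the matched branches, and deleting the root edge if it occurs twice.
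\end{lemma}
\begin{proof}
Group the pairs of labelings by the partial matching $\pi$ of interior vertices that receive equal labels. There are $s^{O(s)}$ groups. Edges that occur twice disappear, because $X_{j\nu}^2=1$. Suppose $r$ pairs are merged and $z$ of the merged vertices become isolated. No other interior vertex can become isolated.

Each merged vertex $v$ carries the factor $N_v^{-1}$. If it is isolated, summing over its label cancels this factor, up to $1+O(s/n)$. Otherwise a factor $N_v^{-1/2}$ is left over beyond the normalization (\ref{eq:hat}). By (\ref{eq:norm}), the group has norm at most $n^{-(r-z)/2+o(1)}$, which is negligible unless $z=r$. Now $z=r$ means that every edge at a matched vertex is doubled. This says exactly that $\pi$ is an isomorphism between unions of branches. Such a group equals $(1+O(s^2/n))\widehat{\Delta_\pi}$.
\end{proof}

\begin{lemma}\label{lem:mult}
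Let $\Gamma$ be connected with distinct roots of any types, or a single vertex. Let $v$ be its second root. Let $X'=X$ if $v$ is a row vertex and $X'=X^T$ otherwise. Then
\[
\widehat\Gamma X'/\sqrt n=\sqrt{N_{v'}/n}\;\widehat{\Gamma^+}+1_{\deg v=1}\sqrt{N_v/n}\;\widehat{\Gamma^-}+M,\qquad\|M\|_*\le n^{-1/2+o(1)}.
\]
Here $\Gamma^+$ has a new leaf $v'$ attached to $v$ as its second root. In $\Gamma^-$ the vertex $v$ is deleted and its neighbor is the second root.
\end{lemma}
\begin{proof}
Consider $\sum_j\widehat\Gamma_{ij}X'_{jl}$. The labelings in which no vertex of the type opposite to $v$ has label $l$ give the first term. In the other labelings some such vertex $v''$ has label $l$. Then $v''$ becomes the second root, $v$ becomes interior, and the edge $vv''$ is added if absent and removed if present. If $v$ is not isolated afterwards, the term has norm at most $n^{-1/2+o(1)}$ by (\ref{eq:norm}). It is isolated exactly when $vv''$ was its only edge. In that case summing over its $N_v-O(s)$ possible labels gives the second term.
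\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:calc}]
(a) Let $z_k$ be the $(i,\mu)$ entry of the matrix obtained by gluing $k$ copies of $Z$ at the roots, with no root edge. Thus $z_0=1$ and $z_1=\widehat Z_{i\mu}$. Lemma \ref{lem:prod} gives $z_kz_1\simeq z_{k+1}+kz_{k-1}$, so $z_k\simeq\He_k(z_1)$. The entry of $\widehat{Z^{[k]}}$ is $X_{i\mu}^{k+1}z_k$, and $X_{i\mu}^k\He_k(z_1)=\He_k(X_{i\mu}z_1)$. This proves (a).

(b) Suppose that neither the second root nor any interior vertex of $\Delta$ is isolated. The count used for (\ref{eq:norm}), with the second root treated as interior, gives $\E(\frac1m\sum_\nu\widehat\Delta_{i\nu})^2\le n^{o(1)}/m$. This proves the second claim. Now apply Lemma \ref{lem:prod} to two diagrams of $\cH_0$. Every branch touches the second root. That root is therefore isolated in $\Delta_\pi$ only if $\pi$ is an isomorphism of the whole diagrams, and then all entries of $\widehat{\Delta_\pi}$ are $1$. Hence
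\begin{equation}
\frac1m\sum_\nu\widehat\Gamma_{i\nu}\widehat{\Gamma'}_{i\nu}\simeq\ip{\Gamma,\Gamma'}.\label{eq:avg}
\end{equation}
Taking $\Gamma'=p_1$ proves the first claim.

(c) Put $K=(\widehat YX^T+X\widehat Y^T)/n$. We compute $KX$ by applying Lemma \ref{lem:mult} twice. For $Y=\Gamma^{a,a'}$, multiplication by $X^T/\sqrt n$ lengthens or shortens the tail that ends in a column vertex. This is the operator $D$. A tail of length zero is not shortened, since the roots of $\Gamma$ have degree at least three. Adding the transpose and multiplying by $X/\sqrt n$ then acts at each of the two row ends. This is $D^*$. For $Y=p_k$ the first step gives $p_{k+1}+\sqrt\alpha\,p_{k-1}$, whose matrix is symmetric, and the second step gives (\ref{eq:T}).

The error $M$ of the first step remains small after the second. Indeed, Cauchy--Schwarz, (F1) and $\E\|X\|_{\rm op}^4=O(n^2)$ give $\|(M+M^T)X/\sqrt n\|_*\le n^{o(1)}\|M\|_*$. Thus $(KX)_{i\mu}\simeq\widehat{TY}_{i\mu}$. By (b), $K_{ii}\simeq2\alpha\ip{Y,p_1}$, and the first claim follows.

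The first step also shows that, off the diagonal, $\sqrt nK$ equals $M+M^T$ plus a combination of diagrams with two distinct row roots. Each of these diagrams has one branch, which touches both roots. By equivariance, each row of $(M+M^T)/\sqrt n$ has mean squared norm at most $n^{-1+o(1)}$. The proofs of Lemma \ref{lem:prod} and (\ref{eq:avg}) apply to two row roots, with an extra factor $m/n$ from the normalization. So $\sum_{j\ne i}K_{ij}^2$ is, up to a negligible term, a constant independent of $i$. To identify the constant, average over $i$ and use
\[
\tfrac1n\|K\|_F^2=\tfrac2{n^2}\sum_{i,\mu}\widehat Y_{i\mu}(KX)_{i\mu}\simeq2\alpha\ip{Y,TY}.
\]
Subtracting $K_{ii}^2\simeq4\alpha^2\ip{Y,p_1}^2$ leaves $Q(Y)$.

(d) We show that the squared gradient of $g=\widehat Z_{i\mu}$ is nearly constant, a device familiar from normal approximation \cite{Led}. Let $\cN$ multiply each multilinear monomial by its degree. Checking one variable at a time gives
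\[
\sum_e(\partial_eg)^2=g\,\cN g-\tfrac12\cN(g^2).
\]
Let $\Gamma,\Gamma'$ be series diagrams with $d,d'$ edges. By Lemma \ref{lem:prod}, the product of their entries is $\ip{\Gamma,\Gamma'}$, plus a homogeneous multilinear polynomial of degree $d+d'$, plus a negligible term. The operator $\frac12(d+d'-\cN)$ kills the homogeneous part. Hence $\sum_e(\partial_eg)^2$ is a constant in $[0,s^2]$ plus a negligible term. Take $q=\log n$. Since $q^{O(s^2)}=n^{o(1)}$ and $\E g=0$, (F1) and (F2) give $\|g\|_q=O(s\sqrt q)=O((\log n)^{5/6})$. Markov's inequality gives $P(|g|>\log n)\le n^{-9}$ for large $n$. A union bound finishes the proof.
\end{proof}

By (c) and continuity, $Q\ge0$ on $\cH$.

\subsection{From diagrams to exact inequalities}

\begin{theorem}[Transfer]\label{thm:transfer}
Let $Z\in\cS$ be a unit vector, let $f\in L^2(\gamma)$ satisfy $f\ge c\ge0$, and let $Y\in\cH$ and $\epsilon>0$.
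\begin{enumerate}
\item If $Y=f[Z]$, then with high probability there is a matrix $V$ such that, for all $i,\mu$,
\[
X_{i\mu}V_{i\mu}\ge c,\qquad\frac1m\sum_\nu X_{i\nu}V_{i\nu}\ge f_0-\epsilon,\qquad\Big|\sum_\nu V_{i\nu}\Big|\le\epsilon n,\qquad\|\cJ(V)_i\|_2^2\le Q(Y)+\epsilon .
\]
\item If $T_0Y=f[Z]$, then with high probability there is an admissible $J$ such that, for all $i,\mu$,
\[
X_{i\mu}(JX)_{i\mu}\ge c-\epsilon,\qquad\|J_i\|_2^2\le Q(Y)+\epsilon .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Polynomials are dense in $L^4(\gamma)$. Approximate $\sqrt{f-c}$ there, square, and add a constant slightly above $c$. This gives polynomials $\tilde f$ with $\inf\tilde f>c$ that are arbitrarily close to $f$ in $L^2(\gamma)$. By (\ref{eq:lip}) we can then choose a unit vector $\tilde Z\in\cS\cap\cH_0$ so that $\tilde f[\tilde Z]\in\cH_0$ is as close to $f[Z]$ as we wish. Part 1 follows from Theorem \ref{thm:calc}(a)--(c), with $V$ the matrix of $\tilde f[\tilde Z]$.

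For part 2, choose $Y'\in\cH_0$ close to $Y$. Then $T_0Y'-\tilde f[\tilde Z]$ is a small element of $\cH_0$. By (\ref{eq:DD}), every $W\in\cP$ satisfies
\begin{equation}
T_0W-W\in\cS,\qquad\|T_0W-W\|=\sqrt{2\alpha}\,\|W\|.\label{eq:TW}
\end{equation}
Subtract from $Y'$ the $\cP$-component of $T_0Y'-\tilde f[\tilde Z]$. We obtain $Y_0\in\cH_0$ with
\[
T_0Y_0=\tilde f[\tilde Z]+\beta p_1+S_0,\qquad S_0\in\cS\cap\cH_0,
\]
where $\|Y_0-Y\|$, $|\beta|$ and $\eta_0=\|S_0\|$ are as small as we wish. None of these objects depends on $n$. If $S_0=0$, take $J=\cJ(\widehat Y_0)$.

Otherwise the entries of $\widehat S_0$ are small on average but unbounded, and they may violate some constraints. We remove them by repeatedly completing a square. Given $S_j=\eta_jZ_j$ with $\|Z_j\|=1$, put
\[
W_j=\eta_j^{3/2}Z_j^{[2]},\qquad S_{j+1}=T_0W_j-W_j .
\]
By (\ref{eq:TW}), $\eta_{j+1}=2\sqrt\alpha\,\eta_j^{3/2}\le\eta_j^{5/4}$ when $\eta_0$ is small. Thus $\sum_j\sqrt{\eta_j}\to0$ as $\eta_0\to0$, and $\eta_L\le(\log n)^{-2}$ for some $L=O(\log\log\log n)$. The number of vertices at most doubles in each step. It therefore stays below $(\log\log n)^{O(1)}\le s$, and Theorem \ref{thm:calc} applies to $Z_0,\dots,Z_L$ and to $Y_L=Y_0+\sum_{j<L}W_j$. We have
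\[
T_0Y_L=\tilde f[\tilde Z]+\beta p_1+\sum_{j<L}(S_j+W_j)+S_L .
\]
Take $J=\cJ(\widehat Y_L)$ and write $z_j=X_{i\mu}(\widehat Z_j)_{i\mu}$. With high probability, for all $i,\mu$,
\[
X_{i\mu}(JX)_{i\mu}\ge c-|\beta|+\sum_{j<L}\Big(\eta_jz_j+\eta_j^{3/2}(z_j^2-1)\Big)-\eta_L\log n-O(Ln^{-1/4}).
\]
Whatever the value of $z_j$, the $j$-th summand is at least $-\frac14\eta_j^{1/2}-\eta_j^{3/2}\ge-\sqrt{\eta_j}$. The right side is therefore at least $c-\epsilon$ if the initial errors are small and $n$ is large. Finally, $\|Y_L-Y\|$ is small uniformly in $n$, so Theorem \ref{thm:calc}(c) gives the bound on $\|J_i\|_2$.
\end{proof}

\subsection{The one-sided tool}

The function $(z+x)_+$ has Hermite coefficients $f_0=\psi(x):=\phi(x)+x\Phi(x)$ and $f_1=\Phi(x)$. Its squared norm is $\Phi(x)+x\psi(x)$, and that of its derivative is $\Phi(x)$. Since $\psi(x)-x=\psi(-x)$,
\[
\sum_{k\ge2}f_k^2=v(x):=\Phi(x)\Phi(-x)-\psi(x)\psi(-x),\qquad\sum_{k\ge2}kf_k^2=\Phi(x)\Phi(-x).
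\]

\begin{theorem}[Nonnegative elements]\label{thm:fix}
Let $u\in\cK$ and $w\in\ell^2(\cI)$ satisfy $\ip{u,p_1}=\ip{w,\delta}=1$. Put $\tau=\|u\|^2-1$ and $\Lambda=\|w\|^2-1$, and assume $\tau>0$. Suppose $x\in\R$ satisfies
\begin{equation}
\Lambda\Phi(-x)<\Phi(x),\qquad F(x,\Lambda,\tau):=\Phi(x)^2-\Lambda v(x)-\tau\psi(x)^2\ge0.\label{eq:cond}
\end{equation}
Then there are $c\ge0$ and a unit vector $Z\in\cS$ such that $f(z)=(z+x)_++c$ satisfies
\[
f[Z]=f_0u+W\otimes w,\qquad W=f_{\ge2}[Z].
\]
Moreover, $c>0$ if and only if $F(x,\Lambda,\tau)>0$.
\end{theorem}
\begin{proof}
Choose $c\ge0$ so that $f_0=\psi(x)+c$ satisfies $\tau f_0^2=\Phi(x)^2-\Lambda v(x)$. Consider the map
\[
Z\longmapsto\frac{f_0(u-p_1)+f_{\ge2}[Z]\otimes(w-\delta)}{\Phi(x)} .
\]
The two terms in the numerator are orthogonal elements of $\cS$, with squared norms $\tau f_0^2$ and $\Lambda v(x)$. So the map preserves the unit sphere of $\cS$. By (\ref{eq:lip}), its squared Lipschitz constant is at most $\Lambda\Phi(-x)/\Phi(x)<1$. At its fixed point, $f[Z]=f_0p_1+\Phi(x)Z+W$ has the stated form.
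\end{proof}

We also need one spectral computation. Let $\varrho,\varrho'$ be the spectral measures of $A,A'$ at site $0$, and let $R(z),R'(z)$ be their Cauchy transforms. Deleting site $0$ turns each operator into the other. Hence $R=1/(z-\alpha R')$ and $R'=1/(z-R)$. It follows that $zR-1=\alpha(zR'-1)$, so $\varrho'=\varrho/\alpha$ away from $0$. Solving for $R$ shows that the image of $\varrho$ under $t\mapsto t^2$ is the Marchenko--Pastur law $\nu_\alpha$. This law has an atom of mass $(1-\alpha)_+$ at $0$ and density
\[
\frac{\sqrt{(\lambda_+-\lambda)(\lambda-\lambda_-)}}{2\pi\lambda}\quad\text{on }[\lambda_-,\lambda_+],\qquad\lambda_\pm=(1\pm\sqrt\alpha)^2 .
\]
For $\omega>0$, (\ref{eq:DD}) and symmetrization give
\begin{equation}
\begin{split}
\vartheta(\omega):=\ip{\delta,D^*(DD^*+\omega)^{-1}D\delta}&=\iint\frac{t'^2}{t^2+t'^2+\omega}\,d\varrho(t)\,d\varrho'(t')\\
&=\frac1{2\alpha}\iint\frac{\lambda+\lambda'}{\lambda+\lambda'+\omega}\,d\nu_\alpha(\lambda)\,d\nu_\alpha(\lambda').
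\end{split}\label{eq:theta}
\end{equation}
If $\alpha>1$, then $A^2\ge\lambda_->0$, because site $0$ is cyclic for $A$. In that case (\ref{eq:theta}) also holds at $\omega=0$.

\section{Bounding the capacity -- zero margin}\label{sec:cap}

In this section we apply Theorem \ref{thm:fix} first to the primal problem and then to the dual. Assume $\alpha>1$. Then $DD^*$ is invertible, and $\Pi=D^*(DD^*)^{-1}D$ is the orthogonal projection onto the range of $\sT$. By (\ref{eq:theta}),
\[
\theta:=\|\Pi\delta\|^2=\vartheta(0)=\frac1{2\alpha}.
\]
On $\cK$ the operator $T$ is invertible, since its spectrum lies in $[2\lambda_-,2\lambda_+]$. By (\ref{eq:T}), the vector $B=\sum_{j\ge0}(-1/\sqrt\alpha)^jp_{2j+1}$ satisfies
\[
TB=2\alpha p_1,\qquad\ip{B,p_1}=1,\qquad\|B-p_1\|^2=\frac1{\alpha-1}.
\]
Call a pair $(\Lambda,\tau)$ \emph{good} if both inequalities in (\ref{eq:cond}) hold strictly for some $x$.

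\medskip\noindent\emph{The primal problem.}
Take $u=p_1-(\alpha-1)(B-p_1)$ and $w=\Pi\delta/\theta$. Then $\ip{u,B}=0$ and
\begin{equation}
(\Lambda,\tau)=(2\alpha-1,\ \alpha-1).\label{eq:ppair}
\end{equation}
Suppose this pair is good. Theorem \ref{thm:fix} gives $f\ge c>0$ with $f[Z]=f_0u+W\otimes w$. This element lies in the range of $T$, say $f[Z]=TY$. Moreover,
\[
2\alpha\ip{Y,p_1}=\ip{TY,B}=f_0\ip{u,B}=0,
\]
so $T_0Y=f[Z]$. By part 2 of Theorem \ref{thm:transfer}, $X$ is stored with high probability, with a margin bounded away from zero.

\medskip\noindent\emph{The dual problem.}
Take $u=B$ and $w=(I-\Pi)\delta/(1-\theta)$. Then $\sT w=0$ and
\begin{equation}
(\Lambda,\tau)=\Big(\frac1{2\alpha-1},\ \frac1{\alpha-1}\Big).\label{eq:dpair}
\end{equation}
Suppose this pair is good. Theorem \ref{thm:fix} gives $f\ge c>0$ with $Y:=f[Z]=f_0B+W\otimes w$. Now $TY=2\alpha f_0p_1$, so $T_0Y=0$ and $Q(Y)=0$. Fix $d\in(0,ck_0)$ and apply part 1 of Theorem \ref{thm:transfer} with $\epsilon=\min(d^2,d/2)$. By (\ref{eq:kashin}) and part 2 of Theorem \ref{thm:dual}, with high probability (\ref{eq:weak}) has only the zero solution.

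\medskip\noindent\emph{Matching the two bounds.}
Passing to the dual has replaced both parameters by their reciprocals. The scalar conditions have the same symmetry. Indeed, substitution shows that both inequalities in (\ref{eq:cond}) are equalities at
\[
\Lambda(x)=\frac{\Phi(x)}{\Phi(-x)},\qquad\tau(x)=\frac{\Phi(x)\psi(-x)}{\Phi(-x)\psi(x)} .
\]
So every pair with $\Lambda<\Lambda(x)$ and $\tau<\tau(x)$ is good. Also $\Lambda(-x)=1/\Lambda(x)$ and $\tau(-x)=1/\tau(x)$.

The function $\phi(x)-x\Phi(x)$ is positive for $x\le0$ and decreases strictly to $-\infty$ on $[0,\infty)$. Let $x_s$ be its unique zero, and let $\alpha_s=1/(2\Phi(-x_s))>1$. Then $\psi(x_s)=2x_s\Phi(x_s)$ and $\psi(-x_s)=x_s(2\Phi(x_s)-1)$. Hence
\begin{equation}
\Lambda(x_s)=2\alpha_s-1,\qquad\tau(x_s)=\frac{2\Phi(x_s)-1}{2\Phi(-x_s)}=\alpha_s-1.\label{eq:meet}
\end{equation}
We can now state the main result.

\begin{theorem}[Exact capacity]\label{thm:cap}
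Let $X$ be an $n\times\lfloor\alpha n\rfloor$ matrix of independent uniform signs.
\begin{enumerate}
\item If $\alpha<\alpha_s$, then with high probability some symmetric $J$ with zero diagonal satisfies (\ref{eq:store}). Its margin can be taken at least a positive constant depending only on $\alpha$.
\item If $\alpha>\alpha_s$, then with high probability no such $J$ exists. In fact, the only symmetric $J$ with zero diagonal and $b\in\R^n$ that satisfy the weak inequalities (\ref{eq:weak}) are $J=0$, $b=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $1<\alpha<\alpha_s$, then (\ref{eq:meet}) shows that the pair (\ref{eq:ppair}) is good, with $x=x_s$. Smaller $\alpha$ follow by discarding patterns. If $\alpha>\alpha_s$, then the pair (\ref{eq:dpair}) is good, with $x=-x_s$.
\end{proof}

\noindent{\bf Capacity of the symmetric Hopfield network:}
\[
\boxed{\ \alpha_s=\frac1{2\Phi(-x_s)}\approx1.632,\qquad\phi(x_s)=x_s\Phi(x_s),\qquad x_s\approx0.506.\ }
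\]
Below this threshold, $\alpha n$ random vertices of the cube are all strict local maxima of one quadratic form. Above it, they cannot all be local maxima of any quadratic polynomial that is nonconstant on the cube.

As a check, replace $\theta=1/(2\alpha)$ by $1/\alpha$, the ratio of unknowns to constraints when symmetry is dropped. The pair (\ref{eq:ppair}) becomes $(\alpha-1,\alpha-1)$. The matching equations then give $x=0$ and $\alpha=2$, which is Cover's value.

\section{Bounding the margin -- all loads}\label{sec:margin}

We now allow any $\alpha>0$ and replace the projections of Section \ref{sec:cap} by resolvents. For $\omega>0$ define
\begin{equation}
\begin{split}
g(\omega)&=\ip{\delta,(\sT+\omega)^{-1}\delta}=\frac{1-\vartheta(\omega)}\omega,\\
r(\omega)&=\ip{p_1,(T+\omega)^{-1}p_1}=\frac1\alpha\int\frac{\lambda}{2\lambda+\omega}\,d\nu_\alpha(\lambda).
\end{split}\label{eq:gr}
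\end{equation}
The last equality holds because $T/2$ is tridiagonal on $\cK$ with constant coefficients. Its spectral measure at $p_1$ is the semicircle law on $[\lambda_-,\lambda_+]$, which is $\lambda\,d\nu_\alpha(\lambda)/\alpha$. Take
\[
u=\frac{(T+\omega)^{-1}p_1}{r},\qquad w=\frac{(\sT+\omega)^{-1}\delta}{g},\qquad x=x_\omega:=\Phi^{-1}(\vartheta(\omega)).
\]
Then $\Lambda=-g'/g^2-1$ and $\tau=-r'/r^2-1>0$. Since $\sT\ge0$ and $\sT\delta\ne0$, we have $0<\vartheta<1$ and $-\omega g'<g$. As $\Phi(-x)=\omega g$, the last inequality says $(1+\Lambda)\Phi(-x)<1$. This is the first condition in (\ref{eq:cond}). The second condition concerns the continuous function
\begin{equation}
G(\omega)=\Phi(x_\omega)^2+\Big(1+\frac{g'}{g^2}\Big)v(x_\omega)+\Big(1+\frac{r'}{r^2}\Big)\psi(x_\omega)^2 .\label{eq:G}
\end{equation}
As $\omega\to\infty$, we have $\vartheta\sim1/\omega$ by (\ref{eq:DD}). Also $\Lambda,\tau=O(\omega^{-2})$, while $v(x_\omega)$ and $\psi(x_\omega)$ tend to $0$. So $G>0$ for large $\omega$.

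Whenever $G(\omega)\ge0$, Theorem \ref{thm:fix} gives $Y=f[Z]$ with $f\ge0$, $f_0\ge\psi(x)$ and
\begin{equation}
(T+\omega)Y=\frac{f_0}r\,p_1+\frac1g\,W.\label{eq:res}
\end{equation}
The first parts of Theorems \ref{thm:dual} and \ref{thm:transfer} then show that, for every $\epsilon>0$, with high probability
\begin{equation}
\kappa(X)\le\frac{\sqrt{Q(Y)}}{2\alpha f_0}+\epsilon.\label{eq:up}
\end{equation}

\medskip\noindent\emph{First case: $G(\omega)=0$ for some $\omega>0$.}
Here $f(z)=(z+x)_+$. Put $\beta=1/g-\omega=\omega\Phi(x)/\Phi(-x)$. By (\ref{eq:res}),
\[
T_0Y=(1/r-\omega-2\alpha)\psi(x)\,p_1-\omega\Phi(x)Z+\beta W .
\]
The function $(-z-x)_+=f(z)-z-x$ has mean $\psi(-x)$, linear coefficient $-\Phi(-x)$, and the same higher coefficients as $f$. Hence $T_0Y=h[Z]$, where
\[
h(z)=c'+\beta(-z-x)_+,\qquad c'=(1/r-\omega-2\alpha)\psi(x)-\beta\psi(-x).
\]
Since $(z+x)_+(-z-x)_+=0$, we get $Q(Y)=2\alpha\int fh\,d\gamma=2\alpha c'\psi(x)$. In particular $c'\ge0$. The upper bound (\ref{eq:up}) equals $\sqrt{c'/(2\alpha\psi(x))}+\epsilon$. If $c'>0$, part 2 of Theorem \ref{thm:transfer} gives margins of at least $c'/\sqrt{Q(Y)}-\epsilon=\sqrt{c'/(2\alpha\psi(x))}-\epsilon$. If $c'=0$, the matching lower bound is trivial.

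\medskip\noindent\emph{Second case: $G$ has no zero.}
Then $G>0$ everywhere, and (\ref{eq:up}) holds for every $\omega$. By (\ref{eq:res}), $\ip{Y,TY}\le f_0^2/r+v(x)/g$. Therefore
\[
\frac{Q(Y)}{(2\alpha f_0)^2}\le\frac1{2\alpha}\Big(\frac1r+\frac{v(x)}{g\,\psi(x)^2}\Big)-1 .
\]
Let $\omega\to0$. Then $\vartheta\to(1-(1-\alpha)_+^2)/(2\alpha)\in(0,1)$, so $x$ has a finite limit and $g\to\infty$. Also $r\to\min(\alpha,1)/(2\alpha)$. The right side thus tends to $(1-\alpha)_+/\alpha$.

For $\alpha\ge1$ this upper bound is zero. For $\alpha<1$ the operator $T$ is invertible on $\cK$, and $Y=T^{-1}p_1$ has $\ip{Y,p_1}=1/2$. So $T_0Y=(1-\alpha)p_1$ and $Q(Y)=\alpha(1-\alpha)$. Part 2 of Theorem \ref{thm:transfer}, with a constant function, gives the matching lower bound $\sqrt{(1-\alpha)/\alpha}$.

\begin{theorem}[Exact margin]\label{thm:margin}
Let $\alpha>0$, and let $X$ be an $n\times\lfloor\alpha n\rfloor$ matrix of independent uniform signs. Define $\vartheta,g,r,G$ by (\ref{eq:theta}), (\ref{eq:gr}) and (\ref{eq:G}). Then $\kappa(X)$ converges in probability to a constant $\kappa_s(\alpha)\ge0$.
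\begin{enumerate}
\item If $G$ has a zero $\omega>0$, then for any such zero, with $x=\Phi^{-1}(\vartheta(\omega))$,
\[
\boxed{\ \kappa_s(\alpha)^2=\frac1{2\alpha}\left(\frac1{r(\omega)}-\omega-\omega\,\frac{\Phi(x)\psi(-x)}{\Phi(-x)\psi(x)}\right)-1 .\ }
\]
\item Otherwise $\kappa_s(\alpha)^2=(1-\alpha)_+/\alpha$.
\end{enumerate}
Moreover, $\kappa_s(\alpha)>0$ for $\alpha<\alpha_s$ and $\kappa_s(\alpha)=0$ for $\alpha>\alpha_s$.
\end{theorem}
\begin{proof}
The two cases above give matching upper and lower bounds on $\kappa(X)$. The last assertion follows from Theorem \ref{thm:cap}.
\end{proof}

\section{Discussion}\label{sec:disc}

We determined the storage capacity and the optimal margin of the fully connected Hopfield network with symmetric weights. Symmetry halves the number of free weights, but it lowers the capacity only from $2$ to about $1.632$. Adding biases does not change this value.

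As in \cite{StoUp}, the result rests on a single one-sided statement, here Theorem \ref{thm:fix}. We never had to prove directly that the matrices it produces are optimal. Their optimality follows because the same statement applies to the dual problem, where both parameters are inverted.

Our proof gives no useful rate of convergence and does not describe the transition window around $\alpha_s$. It concerns fixed points and margins, and says nothing about the size of the basins of attraction. Biased or correlated patterns are also not covered, since the diagram calculus uses independent uniform signs.

\end{document}
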